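\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{{\rm e}^{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Cluster expansion for Coulomb and Riesz gases at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a convergent cluster expansion for classical gases whose pair potential is not integrable at infinity. It applies to the potentials $|x|^{-s}$, $d-2\le s<d$, in a neutralizing background and in every dimension $d\ge2$, including the two-dimensional one-component plasma. At high temperature the free energy is analytic, the periodic Gibbs states converge, and all truncated correlations are summable.
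\end{abstract}

\maketitle

\section{Introduction}

A gas should be a featureless fluid at high temperature, and the cluster expansion is the usual way of proving it. The classical theory \cite{Rue} requires a stable pair potential that is integrable at infinity. Poghosyan and Ueltschi \cite{PU} gave it an abstract form that covers discrete, continuous and quantum systems, with attractive or complex interactions. The domain of analyticity has since been enlarged by means of tree inequalities \cite{PY}, recursions \cite{MP} and spectral gaps \cite{GJ}. All these results need the integrability.

It fails for the Coulomb potential and for the Riesz potentials $|x|^{-s}$ with $s<d$. These gases have been studied along two lines. The first is Debye screening. It was proved for dilute three-dimensional Coulomb systems by Brydges and Federbush \cite{Bry,BF} and by Imbrie \cite{Imb}, who included jellium, and for the planar two-component gas by Yang \cite{Yang}. These proofs rely on the exponential decay of the screened potential, a special feature of the Coulomb case.

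The second line uses energy estimates that hold at all temperatures; see \cite{LS} and the surveys \cite{Lew,Ser}. It yields the free energy, limit processes along subsequences, and bounds on fluctuations, such as the hyperuniformity of the planar plasma \cite{Leb}. It does not exclude phase transitions. Convergence and decay of correlations are known for the Riesz gas in dimension one \cite{Bou}. For $d\ge2$ and $d-2<s<d$, we know of no temperature at which analyticity, convergence of the state, or summability of correlations has been proved. For the planar one-component plasma we know of such results on the state only at the exactly solvable Ginibre temperature.

This article proves all three properties at high temperature, for $d\ge2$ and $d-2\le s<d$. The gas is rewritten as a system of polymers with hard cores and complex, stable, integrable pair interactions, to which the theorem of \cite{PU} applies. We use periodic boundary conditions and do not prove uniqueness among all Gibbs states. In the Coulomb case we obtain decay with any prescribed power, which for $d=3$ is weaker than the exponential decay of \cite{Imb}.

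Several ingredients are borrowed. The Mayer expansion of the short-range part, followed by a sine-Gordon transformation and a sum over the wells of the potential, comes from \cite{Bry,BF,Imb}. The decomposition into scales is of the type used in \cite{FL}. The grouping of distant contours is due to Fr\"ohlich and Spencer \cite{FS}; see \cite{ABEH,BC} for its use in long-range Ising models. What we add is an approximate orthogonality of the grouped contours, and an exact representation of their Gaussian couplings by scalar pair interactions. Together they make exponential decay unnecessary, and they allow complex temperatures.

The results are stated in Section \ref{sec results} and applied to charge fluctuations in Section \ref{sec fluct}. The polymer gas is derived in Sections \ref{sec SG} and \ref{sec polymers} and estimated in Section \ref{sec estimates}. The theorems are proved in Section \ref{sec proofs}.

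\section{Long-range gases}
\label{sec results}

Let $d\ge2$, $d-2\le s<d$, and $\alpha=d-s\in(0,2]$. Let $u$ be the potential with Fourier transform $|k|^{-\alpha}$. It is a positive multiple of $|x|^{-s}$, or $-\frac1{2\pi}\log|x|$ if $s=0$. We put $n$ particles on the torus $\T$ of side $L=n^{1/d}$; other densities are obtained by scaling. The periodic potential with neutralizing background and the energy are
\[
u_L(x)=L^{-d}\sum_{k\in\frac{2\pi}L\Z^d\setminus\{0\}}|k|^{-\alpha}\e{\ii k\cdot x},\qquad
E_n=\sum_{i<j}u_L(x_i-x_j)+\frac n2\lim_{x\to0}(u_L-u)(x).
\]
For a bounded measurable function $f$, let
\[
Z_n(\beta,f)=\frac1{n!}\int_{\T^n}\e{-\beta E_n+\sum_if(x_i)}\dd x_1\dots\dd x_n,\qquad Z_n(\beta)=Z_n(\beta,0).
\]
The corresponding Gibbs point process with $f=0$ is denoted by $\mathbb P_{n,\beta}$.

Fix $\delta>0$, with $\delta<\alpha$ if $\alpha<2$. In the Coulomb case $\alpha=2$ the number $\delta$ is arbitrary. There exists $\beta_0=\beta_0(d,s,\delta)>0$ for which the next three theorems hold.

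\begin{theorem}[Free energy]
\label{thm free}
Every $\beta\in(0,\beta_0)$ has a complex neighbourhood in which $Z_n$ has no zeros for all large $n$. The limit of $\frac1n\log Z_n(\beta)$ exists and is real analytic on $(0,\beta_0)$.
\end{theorem}

\begin{theorem}[Thermodynamic limit]
\label{thm limit}
For $\beta\in(0,\beta_0)$, the processes $\mathbb P_{n,\beta}$ converge in distribution as $n\to\infty$ to a translation invariant point process on $\R^d$. The moments of $\sum_if(x_i)$ converge for every continuous $f$ with compact support.
\end{theorem}

Let $c_j(y_1,\dots,y_j)$ be the supremum of the absolute value of the joint cumulant of $\sum_if_1(x_i),\dots,\sum_if_j(x_i)$ under $\mathbb P_{n,\beta}$. The supremum is over measurable $f_l$ that are bounded by $1$ and supported in the unit ball around $y_l$.

\begin{theorem}[Decay of correlations]
\label{thm decay}
For $\beta\in(0,\beta_0)$ and $j\ge2$, the integral
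\[
\int_{\T^{j-1}}\bigl(1+\max_l|y_l-y_1|\bigr)^\delta\,c_j(y_1,\dots,y_j)\,\dd y_2\dots\dd y_j
\]
is bounded uniformly in large $n$.
\end{theorem}

These bounds pass to the limit process, which therefore has no crystalline order. For $\alpha<2$ the range of $\delta$ is the expected one, since Debye--H\"uckel theory predicts a decay like $|x|^{-d-\alpha}$.

We use the following result twice. Let $\mu$ be a complex measure and $I(x,y)$ a symmetric complex interaction, whose real part may be $+\infty$. Let $\bar I=1$ where $\Re I=\infty$, and $\bar I=I$ elsewhere. The Ursell function $U_j(x_1,\dots,x_j)$ is $1/j!$ times the sum, over connected graphs on $\{1,\dots,j\}$, of the product of $\e{-I(x_i,x_l)}-1$ over the edges.

\begin{proposition}[{\cite[Theorem 2.1 and its proof, Proposition 6.1(b)]{PU}}]
\label{prop PU}
Let $a,b\ge0$ satisfy $\int\e{a+2b}\dd|\mu|<\infty$. Assume that $\sum_{i<l}\Re I(x_i,x_l)\ge-\sum_ib(x_i)$ for all finite sequences, and that $\kappa=|\bar I|$ satisfies
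\begin{equation}
\label{KP}
\int\kappa(x,y)\,\e{a(y)+b(y)}\dd|\mu|(y)\le a(x).
\end{equation}
Then
\[
\sum_{j\ge0}\frac1{j!}\int\e{-\sum_{i<l}I(x_i,x_l)}\dd\mu^j=\exp\sum_{j\ge1}\int U_j\,\dd\mu^j,
\]
with absolute convergence. Moreover $|U_j|\le\mathcal T_j[\,|\bar I|\,]$, where
\[
\mathcal T_j[\kappa]=\frac1{j!}\prod_i\e{b(x_i)}\sum_{\rm trees}\ \prod_{\{i,l\}\in\,\rm tree}\kappa(x_i,x_l).
\]
Finally, every symmetric $\kappa\ge0$ that obeys \eqref{KP} satisfies
\begin{equation}
\label{tree sum}
\sum_{j\ge1}j\int\mathcal T_j[\kappa]\,\dd|\mu|(x_2)\dots\dd|\mu|(x_j)\le\e{a(x_1)+b(x_1)}.
\end{equation}
\end{proposition}

\section{Charge fluctuations}
\label{sec fluct}

Let $\mathcal N_R$ be the number of particles in the ball of radius $R\ge1$. Its variance is of order $R^d$ in a gas with short-range forces. Screening should reduce it to $R^{d-1}$ for Coulomb gases \cite{MY}. For the planar one-component plasma, the bound $o(R^2)$ was proved at all temperatures in \cite{Leb}. Theorem \ref{thm decay} gives the predicted order at high temperature.

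\begin{corollary}
For $\beta\in(0,\beta_0)$, we have $\operatorname{Var}\mathcal N_R\le C_\beta R^{d-\min(\delta,1)}$, uniformly for large $n$ and $R\le L/4$, and also for the limit process. In particular, if $s<d-1$ we can take $\delta=1$, and the variance is $O(R^{d-1})$.
\end{corollary}

\begin{proof}
The total number of particles is fixed, so that $\operatorname{Var}\mathcal N_R=-\operatorname{Cov}(\mathcal N_R,n-\mathcal N_R)$. Write the indicators of the ball and of its complement as superpositions of their restrictions to unit balls. Then
\[
\operatorname{Var}\mathcal N_R\le C\int_{|y|\le R+1}\int_{|y'|\ge R-1}c_2(y,y')\le CR^{d-1}\int\min(R,2+|y|)\,c_2(0,y)\,\dd y.
\]
Theorem \ref{thm decay} gives the bound, and Fatou's lemma extends it to the limit.
\end{proof}

\section{Sine-Gordon representation}
\label{sec SG}

From now on $C$ and $c$ denote positive constants that depend only on $d,s,\delta$. Five parameters will be chosen in the following order: $K$ large, $A_0$ large, $\eta$ small, $M$ large, and $N$ large. Constants $C_A$ may also depend on $K$ and $A_0$. None of the constants depends on $n$.

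\subsection{Splitting the potential}

Let $\beta>0$ be small. Take the largest $\ell$ such that $L/\ell$ is an integer and $A=1/(\beta\ell^\alpha)\ge A_0$. Then $A\to A_0$ as $n\to\infty$, and we assume $A\le2A_0$. We measure lengths in units of $\ell$ and write $L$ again for the side of the torus. It is now divided into unit \emph{cells} $B$, and the density is $N=\ell^d$, so that $n=NL^d$. Taking $N$ large amounts to taking $\beta$ small.

We consider the inverse temperature $\beta(1+\tau)$ and a source $f$, both complex, with
\begin{equation}
\label{small}
|\tau|\le N^{-2},\qquad\sup|f|\le N^{-2}.
\end{equation}
In the new units the pair potential, multiplied by the inverse temperature, is $(1+\tau)u_L/(NA)$.

Let $g\ge0$ be smooth, radial and supported in the unit ball, with $\hat g\ge0$ and $\int_0^\infty\hat g(tk)t^{\alpha-1}\dd t=|k|^{-\alpha}$. Define
\begin{align*}
v_\tau(x)&=\frac1A\int_0^1\bigl(1+\tau-\tfrac12t^{6d}\bigr)g(x/t)\,t^{-s-1}\dd t,\\
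\hat G_\tau(k)&=\frac{1+\tau}{A|k|^\alpha}-\hat v_\tau(k)=\frac1{2A}\int_0^1\hat g(tk)t^{\alpha+6d-1}\dd t+\frac{1+\tau}A\int_1^\infty\hat g(tk)t^{\alpha-1}\dd t.
\end{align*}
For $|\tau|\le\frac14$ we have $\Re v_\tau\ge0$, $\|v_\tau\|_1\le C/A$ and $\Re\hat G_\tau>0$. Furthermore,
\begin{equation}
\label{G}
c\le A\,|k|^\alpha(1+|k|)^{6d}\,\hat G_0(k)\le C.
\end{equation}
Let $G_\tau$ be the periodic kernel with these Fourier coefficients and with mean zero. Then
\[
\beta(1+\tau)E_n=\frac1N\sum_{i<j}v_\tau(x_i-x_j)+\frac1{2N}\sum_{i,j}G_\tau(x_i-x_j)+n\,\epsilon_n(\tau).
\]
The constant $\epsilon_n(\tau)$ is affine in $\tau$. It converges as $n\to\infty$, because $(1+\tau)u_L/A-G_\tau=v_\tau-\hat v_\tau(0)L^{-d}$.

\subsection{The short-range part}

For a real function $\phi$, let $\Xi(\phi)$ be the grand-canonical partition function with pair potential $v_\tau/N$ and activity $z\e{\ii\phi(x)+f(x)}$. We apply Proposition \ref{prop PU} with $a=1$, $b=0$ and any measure bounded by $cAN\dd x$. This gives
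\[
\log\Xi(\phi)=\sum_{j\ge1}z^j\int U^\tau_j(x_1,\dots,x_j)\,\e{\ii S(\phi)+S(f)},\qquad S(\phi)=\sum_{l=1}^j\phi(x_l),
\]
whenever the activity is bounded by $2N$, and
\begin{equation}
\label{Mayer}
(2N)^j\int|U^\tau_j|\,\dd x_2\dots\dd x_j\le CN(C/A)^{j-1}\qquad(|\tau|\le\tfrac14).
\end{equation}
The function $U_j^\tau$ vanishes unless the points are linked by steps of length at most $1$.

We fix $z$ as the unique solution in $[\frac N2,\frac{3N}2]$ of $\sum_jjz^j\int U^0_j\,\dd x_2\dots\dd x_j=N$. It satisfies $z/N=1+O(1/A)$. Let $\nu$ be the real measure on finite sequences of points with density $z^jU^0_j/N$. The choice of $z$ means that $\int S(\phi)\dd\nu=\int\phi$. Define the convolution operator $H$ by
\[
\langle\phi,H\phi\rangle=\int S(\phi)^2\dd\nu.
\]
All pairings in this article are bilinear. By \eqref{Mayer}, $H$ is the identity plus the convolution with a real even function $H'$ such that $\int|H'|\e{|x|}\le C/A$. We define $\hat H(k)$ for all $k\in\R^d$ by restricting $H'$ to $[-\frac L2,\frac L2]^d$. Its derivatives are bounded, and $|\hat H-1|\le0.02$ for large $A_0$.

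\subsection{The long-range part}

Let $\tau$ be real, and let $\phi'$ be the centred Gaussian field with covariance $G_\tau/N$. With $\phi=\phi_0+\phi'$, the sine-Gordon transformation reads
\[
Z_n(\beta(1+\tau),f)=(N/z)^n\e{-n\epsilon_n(\tau)}\int_0^{2\pi}\frac{\dd\phi_0}{2\pi}\,\E\bigl[\Xi(\phi)\,\e{-\ii N\int\phi}\bigr].
\]
The integral over the constant $\phi_0$ selects the term with $n$ particles.

Let $\phi_B$ be the average of $\phi$ over $B$. A \emph{height function} $h$ is constant on each cell, with values $h_B\in2\pi\Z$. We insert $1=\sum_h\prod_B1(|\phi_B-h_B|\le\pi)$, which holds almost surely. Adding $2\pi$ to both $h$ and $\phi_0$ changes nothing. We can therefore sum over classes $[h]$ modulo constants and let $\phi_0$ run over $\R$. With $\psi=\phi-h$ we have $\e{\ii\phi}=\e{\ii\psi}$, and so
\[
\log\Xi(\phi)-\ii N\int\phi=N\int\dd\nu-\ii N\int h-\tfrac N2\langle\psi,H\psi\rangle+V(\psi),
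\]
where
\begin{equation}
\label{V}
V(\psi)=N\int\bigl(\e{\ii S}-1-\ii S+\tfrac12S^2\bigr)\dd\nu+\sum_jz^j\int\bigl(U_j^\tau\e{S(f)}-U_j^0\bigr)\e{\ii S},\qquad S=S(\psi).
\end{equation}

Let $G_\tau^{-1}$ annihilate constants, and set
\[
D_\tau=(G_\tau^{-1}+H)^{-1},\quad m^\tau_h=(D_\tau H-1)h,\quad\cE_\tau(h,h')=\tfrac12\langle h,(H-HD_\tau H)h'\rangle.
\]
We write $\cE_\tau(h)=\cE_\tau(h,h)$. Neither $m_h^\tau$ nor $\cE_\tau$ changes when a constant is added to $h$. Completing the square gives
\begin{equation}
\label{square}
\tfrac12\langle\phi,G_\tau^{-1}\phi\rangle+\tfrac12\langle\psi,H\psi\rangle=\cE_\tau(h)+\tfrac12\langle\zeta,D_\tau^{-1}\zeta\rangle,\qquad\psi=m_h^\tau+\zeta.
\end{equation}
We obtain
\begin{equation}
\label{SG}
Z_n(\beta(1+\tau),f)=Z^0_n(\tau)\sum_{[h]}\e{-N\cE_\tau(h)-\ii N\int h}\,\E\Bigl[\e{V(\psi)}\prod_B1(|\psi_B|\le\pi)\Bigr].
\end{equation}
Here $\psi$ is Gaussian with mean $m^\tau_h$ and covariance $D_\tau/N$, and
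\[
Z^0_n(\tau)=(N/z)^n\,\e{-n\epsilon_n(\tau)+N\int\dd\nu}\,(2\pi n\hat H(0))^{-1/2}\prod_{k\ne0}\bigl(1+\hat H(k)\hat G_\tau(k)\bigr)^{-1/2}.
\]
This prefactor is analytic and nonzero for complex $\tau$, and $\frac1n\log Z_n^0(\tau)$ is bounded uniformly in $n$. It converges as $n\to\infty$, by \eqref{G}, \eqref{Mayer} and the convergence of Riemann sums.

\subsection{The screened potential}

Let $J(x)=(1+|x|)^{-d-\alpha'}$, where $\alpha'=\alpha$ if $\alpha<2$ and $\alpha'=3+\delta$ if $\alpha=2$. Distances between cells are taken in the maximum norm on the discrete torus. Set
\[
e_B(h)=\sum_{B'}J(B-B')(h_B-h_{B'})^2,\qquad\|h\|_J^2=\sum_Be_B(h).
\]

\begin{lemma}
\label{lem kernels}
Let $|\tau|\le\frac18$. The derivatives of $D_\tau(x)$ of order at most $5d$ are bounded by $C_AJ(x)$, and so are those of order at most $10d$ when $|x|\ge1$. The derivatives of $D_\tau-D_0$ of order at most $10d$ are bounded by $C_A|\tau|J$ everywhere. Finally, $\cE_0(h)\ge c\|h\|_J^2$.
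\end{lemma}

\begin{proof}
The kernels on $\T$ are periodizations of kernels on $\R^d$. We split their Fourier transforms smoothly into the regions $|k|\le2$ and $|k|\ge1$. In the first region,
\[
\hat D_\tau-\frac1{\hat H}=-\frac{|k|^\alpha}{\hat H\,\bigl(|k|^\alpha+\hat H\,((1+\tau)/A-|k|^\alpha\hat v_\tau)\bigr)},
\]
and the denominator is bounded away from zero. The derivatives of order $j$ are $O(|k|^{\alpha-j})$, and the function is smooth if $\alpha=2$. A dyadic decomposition shows that this part of the kernel is $O(J)$, as are all its derivatives.

In the second region, $\hat G_\tau$ is a multiple of $|k|^{-\alpha-6d}$ plus a function that decreases rapidly with all its derivatives. Its kernel is of class $C^{5d}$, and away from the origin it is smooth and rapidly decreasing. The remainder $\hat D_\tau-\hat G_\tau=-\hat H\hat G_\tau\hat D_\tau$ is $O(|k|^{-12d})$ with all its derivatives. Its kernel is of class $C^{10d}$ and rapidly decreasing. The function $\partial_\tau\hat D_\tau$ decreases rapidly in the second region, and in the first it is controlled by Cauchy's estimate in $\tau$.

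The symbol of $H-HD_0H$ is $\hat H/(1+\hat H\hat G_0)\ge c\min(|k|^\alpha,1)$. On the other hand, $\sum_BJ(B)(1-\cos k\cdot B)\le C|k|^\alpha$. The last claim follows by keeping only $k\in[-\pi,\pi]^d$, where the Fourier transform of the indicator of a cell is bounded below.
\end{proof}

Since $D_\tau H$ preserves constants, the lemma has two consequences. First,
\begin{equation}
\label{form}
\cE_\tau(h,h')=\sum_{B,B'}\kappa_\tau(B-B')(h_B-h_{B'})(h'_B-h'_{B'}),
\end{equation}
where $\kappa_\tau$ is even, $|\kappa_\tau|\le C_AJ$ and $|\kappa_\tau-\kappa_0|\le C_A|\tau|J$. Second, if $h$ is constant on $B$ and the cells around it, then on these cells
\begin{equation}
\label{mean}
\|m^\tau_h\|_{C^{5d}}\le C_A\sum_{B'}J(B-B')|h_{B'}-h_B|.
\end{equation}
The difference $m_h^\tau-m_h^0$ obeys \eqref{mean} with an extra factor $|\tau|$, for every $h$.

\section{Polymer gas}
\label{sec polymers}

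Two cells are adjacent if their distance is $1$, and connectedness refers to this relation. Write $V=\sum_BV_B^0+\sum_YV_Y$, where
\[
V_B^0=z\int_B\bigl(\e{\ii\psi}-1-\ii\psi+\tfrac12\psi^2\bigr).
\]
The term $V_Y$ collects all other contributions to \eqref{V} whose points occupy exactly the set of cells $Y$. Only connected sets $Y$ occur. Let
\[
R^0_B=1(|\psi_B|\le\pi)\,\e{V_B^0}-1,\qquad R_Y=\e{V_Y}-1.
\]
Expanding $\prod_B(1+R_B^0)\prod_Y(1+R_Y)$, we write the integrand of \eqref{SG} as $\sum_{X'}F(X',\psi)$. Here $F(X',\psi)$ is the sum of the products of factors $R$ whose cells have union $X'$. It depends only on $\psi$ and $f$ in $X'$, and it factorizes over the connected components of $X'$.

\subsection{Contours}

Let $r(X)=1+\operatorname{diam}X$. Two sets of cells are \emph{separated} if
\[
\dist(X,X')>M\min\bigl(r(X),r(X')\bigr)^{3/2}.
\]
Start from the connected components of a set, and merge two blocks that are not separated until no such pair remains. Subsets of separated sets are separated. Hence the outcome is the unique finest partition into pairwise separated blocks. A nonempty set is called a \emph{support} if this partition has a single block. Every set is thus, in exactly one way, a union of pairwise separated supports.

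A support is \emph{small} if $r(X)\le L/10$, and \emph{large} otherwise. Two large supports are never separated. For small $X$, let $\bar X$ be the cube of radius $r(X)$ around a chosen cell of $X$. For large $X$, let $\bar X$ be the whole torus.

Let $\Gamma(h)$ be the set of cells that share a face with a cell of different height. A \emph{contour} is a pair $(X,h)$, where $X$ is a support and $\Gamma(h)\subset X$. We normalize $h$ to vanish outside $\bar X$ if $X$ is small, and at the chosen cell if $X$ is large.

Given $[h]$ and $X'$, decompose $\Gamma(h)\cup X'$ into separated supports $X_i$. There are unique contours $(X_i,h_i)$ with $[h]=[\sum_ih_i]$. Indeed, the discrete gradient of $h$, restricted to the edges inside $X_i$, has zero circulation around each plaquette. If $X_i$ is small, it has a primitive $h_i$ on the cube $\bar X_i$. This primitive is constant on the boundary of the cube, which is connected because $d\ge2$, so we can extend it by zero. If there is a large support, it receives what remains of $h$. Conversely, each family of separated contours determines $[h]$.

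The sum over $[h]$ and $X'$ is therefore a sum over families of separated contours. Each contour carries the function
\[
F_{X,h}(\psi)=\sum_{X':\,X'\cup\Gamma(h)=X}F(X',\psi).
\]

\subsection{Pair interactions}

The contours are still coupled through the Gaussian field. We now give each of them its own field. Let $(\theta_B)$ be a smooth partition of unity, made of translates of one function, with $\theta_B$ supported within distance $\frac12$ of $B$. Let $X^+$ consist of $X$ and its adjacent cells. Let $P$ be the centred Gaussian measure with covariance $D_0/N$.

A \emph{polymer} is a quadruple $\gamma=(X,h,\zeta,\tilde\zeta)$, consisting of a contour and two real fields. Its \emph{charge} is the complex distribution
\[
\xi=\sum_{B\in X^+}\theta_B\,\sqrt N\,D_0^{-1}(\zeta+\ii\tilde\zeta).
\]
Let $|\xi|_B$ be the norm of the term $B$ in the Sobolev space $H^{-5d}$, and $|\xi|_B=0$ for $B\notin X^+$. The \emph{size} of the polymer is
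\[
T(\gamma)=|X|+\sum_B|\xi|_B^2+N\|h\|_J^2.
\]
The measure $\mu$ on polymers is the counting measure on contours times
\[
F_{X,h}(m_h^0+\zeta)\,\e{-N\cE_\tau(h)-\ii N\int h+\frac12\langle\xi,(D_\tau-D_0)\xi\rangle+\sqrt N\langle\xi,m_h^\tau-m_h^0\rangle}\,\dd P(\zeta)\,\dd P(\tilde\zeta).
\]
The interaction $I(\gamma,\gamma')$ is $+\infty$ if $X$ and $X'$ are not separated. Otherwise it is
\begin{equation}
\label{I}
I(\gamma,\gamma')=2N\cE_\tau(h,h')-\langle\xi,D_\tau\xi'\rangle-\sqrt N\langle\xi,m^\tau_{h'}\rangle-\sqrt N\langle\xi',m^\tau_h\rangle.
\end{equation}

\begin{proposition}
\label{prop rep}
For all complex $\tau$ and $f$ that satisfy \eqref{small},
\[
Z_n(\beta(1+\tau),f)=Z_n^0(\tau)\sum_{j\ge0}\frac1{j!}\int\e{-\sum_{i<l}I(\gamma_i,\gamma_l)}\dd\mu^j.
\]
\end{proposition}

\begin{proof}
Lemmas \ref{lem activity} and \ref{lem stability} below do not use this proposition. They show that the right side converges absolutely, with a majorant that is independent of $\tau$. Both sides are analytic in $\tau$, so we may assume that $\tau$ is real.

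Fix separated contours $(X_i,h_i)$ and let $h=\sum_ih_i$. Take independent fields $\zeta_i,\tilde\zeta_i$ with law $P$, and define
\[
\Phi(\xi_1,\dots,\xi_j)=\exp\Bigl\{\tfrac12\sum_{i,l}\langle\xi_i,(D_\tau-\delta_{il}D_0)\xi_l\rangle+\sqrt N\sum_i\langle\xi_i,m^\tau_h-m^0_{h_i}\rangle\Bigr\}.
\]
We must show that the expectation of $\prod_iF_{X_i,h_i}(\psi)$ in \eqref{SG} is equal to that of $\Phi\prod_iF_{X_i,h_i}(m^0_{h_i}+\zeta_i)$. Both are integrals of one function against a finite measure on the fields in $\bigcup X_i$. It is enough to compare the Fourier transforms of these two measures.

Let $t_i$ be smooth and supported in $X_i$. By the Cameron--Martin formula and analytic continuation,
\[
\E\bigl[\e{\ii\sum_i\langle t_i,\zeta_i\rangle}\Phi(\xi)\bigr]=\e{-\frac1{2N}\sum_i\langle t_i,D_0t_i\rangle}\,\E\,\Phi\bigl(\xi+\ii t/\sqrt N\bigr).
\]
The law of $\xi$ is invariant under multiplication by a phase, and $\Phi$ is holomorphic. The last expectation is therefore $\Phi(\ii t/\sqrt N)$. After multiplication by $\e{\ii\sum_i\langle t_i,m^0_{h_i}\rangle}$, we get the Fourier transform of the Gaussian field with mean $m_h^\tau$ and covariance $D_\tau/N$.
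\end{proof}

\section{Polymer estimates}
\label{sec estimates}

\subsection{Entropy}

Let $p(X)$ be the number of connected components of $X$. The \emph{weight} of $X$ is $\omega(X)=|X|+\lambda p(X)$, where $\lambda=\log M\ge1$. It matters that the constants in the next lemma do not depend on $M$.

\begin{lemma}
\label{lem entropy}
Every support satisfies $r(X)\le\e{C\omega(X)}$. At most $\e{Ct}$ supports of weight at most $t$ contain a given cell.
\end{lemma}

\begin{proof}
We show by induction on $p(X)$ that $\log r(X)\le C_1\lambda^{1/3}\omega^{2/3}$. This implies the first claim, since $\lambda\le\omega$. If $X$ is connected then $r(X)\le\omega$. Otherwise, follow the heavier block backwards through the mergers that produce $X$. We see that $X$ arises from one component by attaching fewer than $\omega$ supports $X'$, each of weight at most $\omega/2$. Each attachment increases $r$ by at most $2Mr(X')^{3/2}$. As $\frac32\,2^{-2/3}<0.95$,
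\[
\log r(X)\le\log(3M\omega)+0.95\,C_1\lambda^{1/3}\omega^{2/3}.
\]
This closes the induction if $C_1$ is large.

Now build a spanning tree on the cells of $X$. Use edges of length $1$ inside the components, and one shortest edge for each merger. If the lighter block has weight $\omega'$, the logarithm of the length of this edge is at most $C\omega'(\lambda/\omega')^{1/3}$. Share this cost among the components of the lighter block, in proportion to their weights. Whenever a component lies in the lighter block, the weight of its block at least doubles. The logarithms of all the lengths thus add up to at most $C\omega$.

There are at most $4^j$ rooted plane trees with $j$ vertices. The number of choices for the $j-1$ displacements along the edges is at most $\e{(d+1)Ct}\bigl(\sum_{x\ne0}|x|^{-d-1}\bigr)^{j-1}$. Summing over $j\le t$ gives the second claim.
\end{proof}

\subsection{Activities}

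\begin{lemma}
\label{lem activity}
Given a constant $C_*$, we can choose $K,A_0,\eta$ so that the following holds for every $M\ge8$ and all large $N$. There is a positive measure $\bar\mu\ge|\mu|$, independent of $\tau$ and $f$ and invariant under lattice translations, such that for each cell $B$
\begin{equation}
\label{activity}
\int_{X\ni B}\e{4\eta T(\gamma)+C_*\omega(X)}\dd\bar\mu(\gamma)\le N^{-1/10}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: pointwise bound.} Let $[\psi]_B^2$ be the sum of the squared $L^2(B)$ norms of the derivatives of $\psi$ of orders $1$ to $d$, and let $\sigma_B=\sup_B|\psi|$. By the Sobolev inequality,
\[
\sup_B|\psi-\psi_B|^2\le C[\psi]_B^2,\qquad\sigma_B^2\le2\int_B\psi^2+C[\psi]_B^2.
\]
For $|y_0|\le\pi$ and all real $y$,
\[
\cos y-1+\tfrac12y^2\le0.4\,y^2+11\,(y-y_0)^2.
\]
Indeed, $1-\cos y\ge0.1\,y^2$ for $|y|\le4$, while $|y-y_0|\ge(1-\frac\pi4)|y|$ otherwise. Hence, for large $A_0$,
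\begin{equation}
\label{R0}
|R_B^0|\le1+\exp\Bigl\{N\Bigl(0.41\int_B\psi^2+C[\psi]_B^2\Bigr)\Bigr\}.
\end{equation}

Let $t=\e K$. We have $|\e{\ii S}-1-\ii S+\frac12S^2|\le\min(S^2,|S|^3)$. The second term of \eqref{V} is controlled by Cauchy's estimate in $(\tau,f)$ and by \eqref{small}. If $A_0$ is large in terms of $K$, then \eqref{Mayer} gives
\begin{equation}
\label{VY}
\sum_{Y\subset X}t^{|Y|}|V_Y|\le\sum_{B\in X}\Bigl(0.01\,N\min(\sigma_B^2,\sigma_B^3)+\frac{C_A}N\Bigr).
\end{equation}
Note that $1+t^{|Y|}|R_Y|\le\exp(t^{|Y|}|V_Y|)$. For nonempty $X$ we deduce
\[
|F(X,\psi)|\le t^{-|X|}\Bigl[\prod_{B\in X}(1+t|R^0_B|)\prod_{Y\subset X}(1+t^{|Y|}|R_Y|)-1\Bigr]\le t^{-|X|}\Bigl[\prod_{B\in X}\Pi_B-1\Bigr],
\]
where $\Pi_B$ is $1+t|R_B^0|$ times the exponential of the term $B$ in \eqref{VY}. Set
\[
q_X(\psi)=\sum_{B\in X}\Bigl(0.45\int_B\psi^2+C_0[\psi]_B^2\Bigr),
\]
with $C_0$ large and depending only on $d$. If $\sigma_B\le N^{-2/5}$, then $\Pi_B\le\exp(C_AN^{-1/5})$. Otherwise \eqref{R0} gives
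\[
\Pi_B\le C_A\e{Nq_B-0.01N\sigma_B^2}\le C_A\e{Nq_B-0.01N^{1/5}}.
\]
Whether or not the second case occurs in $X$, we get for connected $X$ and large $N$
\[
|F(X,\psi)|\le C_AN^{-1/5}(2\e{-K})^{|X|}\,\e{Nq_X(\psi)}.
\]

The sum that defines $F_{X,h}$ has $2^{|\Gamma(h)|}$ terms. In each of them, $X'$ has at least $|X|-|\Gamma(h)|$ cells and at least $p(X)-|\Gamma(h)|$ components. Also $|\Gamma(h)|\le C\|h\|_J^2$. If $N$ is large in terms of $\eta$ and $M$, it follows that
\[
|F_{X,h}(\psi)|\le N^{-1/10}\exp\bigl\{-(K-1)\omega(X)+\eta N\|h\|_J^2+Nq_X(\psi)\bigr\}.
\]
By Lemma \ref{lem kernels}, \eqref{form} and \eqref{mean}, the real part of the exponent in $\mu$ is at most $-N\cE_0(h)+C_A|\tau|T$. We can therefore take
\[
\dd\bar\mu=N^{-1/10}\exp\bigl\{-(K-1)\omega(X)+2\eta T+Nq_X(m_h^0+\zeta)-N\cE_0(h)\bigr\}\,\dd P\,\dd P.
\]

\emph{Step 2: Gaussian integrals.} Let $\psi=\phi-h=m_h^0+\zeta$. By \eqref{G} and $\alpha\le2$,
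\[
\sum_B[\psi]_B^2=\sum_B[\phi]_B^2\le\frac CA\langle\phi,G_0^{-1}\phi\rangle.
\]
Moreover $\frac12\langle\psi,H\psi\rangle\ge0.49\int\psi^2$. For large $A_0$, the identity \eqref{square} then gives
\begin{equation}
\label{domination}
q_X(m_h^0+\zeta)\le0.92\,\bigl(\cE_0(h)+\tfrac12\langle\zeta,D_0^{-1}\zeta\rangle\bigr).
\end{equation}

The integral of $\exp(1.05\,Nq_X(m_h^0+\zeta))$ is Gaussian. It equals a determinant factor times the exponential of
\[
N\sup_\zeta\bigl(1.05\,q_X(m_h^0+\zeta)-\tfrac12\langle\zeta,D_0^{-1}\zeta\rangle\bigr)\le0.966\,N\cE_0(h).
\]
By \eqref{domination} with $h=0$, the determinant factor is at most $\exp(CN\int q_X(\zeta)\dd P)$. This is at most $\e{C|X|}$, with $C$ independent of $A$, because $\hat D_0\le C(1+|k|)^{-6d}$.

Next, $1/\hat D_0\le C_A(1+|k|)^{6d+2}$. The terms of $\xi$ thus form a Gaussian vector in $\bigoplus_{B\in X^+}H^{-5d}$ whose covariance has norm at most $C_A$ and trace at most $C_A|X|$. If $\eta$ is small in terms of $A_0$, the expectation of $\exp(126\,\eta\sum_B|\xi|_B^2)$ is at most $2^{|X|}$. We apply H\"older's inequality with exponents $1.05$ and $21$, and we use $\cE_0(h)\ge c\|h\|_J^2$. For a fixed contour and small $\eta$,
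\[
\int\e{4\eta T}\dd\bar\mu\le N^{-1/10}\,\e{-(K-C)\omega(X)-cN\|h\|_J^2}.
\]

\emph{Step 3: sum over contours.} Given $X$, the function $h$ is determined by its increments along at most $d|X|$ edges. So the sum of $\e{-cN\|h\|_J^2}$ over $h$ is at most $2^{|X|}$ for large $N$. By Lemma \ref{lem entropy}, \eqref{activity} holds once $K$ exceeds a constant that depends only on $d,s,\delta$ and $C_*$.
\end{proof}

\subsection{Stability}

For a contour with small support we have
\begin{equation}
\label{Poincare}
\sum_Bh_B^2\le Cr(X)^\alpha\|h\|_J^2.
\end{equation}
If $\alpha=2$ this is the Poincar\'e inequality. If $\alpha<2$ it holds because $\sum_{B'\notin\bar X}J(B-B')\ge c\,r(X)^{-\alpha}$ for $B\in\bar X$.

\begin{lemma}
\label{lem stability}
If $M$ is large, every finite sequence of polymers satisfies
\[
\sum_{i<l}\Re I(\gamma_i,\gamma_l)\ge-\eta\sum_iT(\gamma_i).
\]
\end{lemma}

\begin{proof}
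We may assume that the supports are pairwise separated. Let $\Sigma=\sum_i\|h_i\|_J^2$, and let $\cE$ be any form of the type \eqref{form}. We first prove the approximate orthogonality
\begin{equation}
\label{orth}
\Bigl|\sum_{i\ne l}\cE(h_i,h_l)\Bigr|\le C_AM^{-\alpha/2}\,\Sigma.
\end{equation}

A small support belongs to class $j$ if $2^j\le r(X)<2^{j+1}$. A large support belongs to a class above all others. Let $h^{(j)}$ be the sum of the heights in class $j$, and $h^{(>j)}$ the sum over the higher classes. Put
\[
\rho_j=\tfrac12M2^{3j/2},\qquad\varepsilon_j=(2^j/\rho_j)^{\alpha/2}\le CM^{-\alpha/2}2^{-j\alpha/4}.
\]
The cubes $\bar X_i$ of class $j$ are at distance at least $\rho_j$ from one another. The function $h^{(>j)}$ is constant within distance $\rho_j$ of each of them. We also have $\sum_{|B|\ge\rho}J(B)\le C\rho^{-\alpha}$.

By \eqref{Poincare}, the pairs inside class $j$ contribute at most $C_A\rho_j^{-\alpha}\sum_B(h^{(j)}_B)^2\le C_A\varepsilon_j^2\Sigma$. For the other pairs, the Cauchy--Schwarz inequality gives
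\[
|\cE(h^{(j)},h^{(>j)})|\le C_A\sum_B|h^{(j)}_B|\,\rho_j^{-\alpha/2}\,e_B(h^{(>j)})^{1/2}\le C_A\,\varepsilon_j\,\Sigma^{1/2}\,\|h^{(>j)}\|_J.
\]
Apply these two bounds first to the form $\|\cdot\|_J^2$, descending from the highest class. As $\sum_j\varepsilon_j$ is small, we find $\|h^{(>j)}\|_J^2\le2\Sigma$ for all $j$, and $\|h\|_J^2\le2\Sigma$ for $h=\sum_ih_i$. Inserting this in the same bounds for $\cE$ proves \eqref{orth}.

By Lemma \ref{lem kernels}, the terms $\langle\xi_i,D_\tau\xi_l\rangle$ add up to at most $C_AM^{-\alpha}\sum_iT(\gamma_i)$ in absolute value. The remaining terms of \eqref{I} add up to $-\sqrt N\sum_i\langle\xi_i,m^\tau_{h-h_i}\rangle$. The function $h-h_i$ is constant within distance $M/2$ of any $B\in X_i^+$. By \eqref{mean}, this last sum is bounded by
\[
C_AM^{-\alpha/2}\sqrt N\sum_i\sum_{B\in X_i^+}|\xi_i|_B\bigl(e_B(h)^{1/2}+e_B(h_i)^{1/2}\bigr)\le C_AM^{-\alpha/2}\sum_iT(\gamma_i),
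\]
since the sets $X_i^+$ are disjoint. It remains to choose $M$ such that the sum of the three bounds is at most $\eta\sum_iT(\gamma_i)$.
\end{proof}

\subsection{Integrability}

We check \eqref{KP} with extra weights, which will give the decay of correlations. Let
\[
\Omega(\gamma,\gamma')=\Bigl(1+\frac{\dist(X,X')}{\max(r(X),r(X'))}\Bigr)^\delta,\qquad\dd\tilde\mu=(4r(X)^3)^\delta\,2^{|X|}\,\e{\eta T}\dd\bar\mu.
\]

\begin{lemma}
\label{lem KP}
For large $N$ we have $\int|\bar I(\gamma,\gamma')|\,\Omega(\gamma,\gamma')\,\e{2\eta T(\gamma')}\dd\tilde\mu(\gamma')\le\eta T(\gamma)$.
\end{lemma}

\begin{proof}
Write $r=r(X)$ and $r'=r(X')$. By Lemma \ref{lem entropy}, any fixed power of $Mr'$ is at most $\e{C\omega(X')}$. We choose $C_*$ accordingly in Lemma \ref{lem activity}; it depends only on $d$ and $\delta$. Using translation invariance and $T\le\e{\eta T}/\eta$, we get for every cell $B$
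\begin{equation}
\label{near}
\int_{\dist(B,X')\le10Mr'^{3/2}}(2Mr'^{3/2})^\delta\,T(\gamma')\,\e{2\eta T(\gamma')}\dd\tilde\mu(\gamma')\le\frac C\eta N^{-1/10}.
\end{equation}
If $X'$ is not separated from $X$, it lies within distance $Mr'^{3/2}$ of a cell of $X$. These polymers contribute at most $|X|$ times \eqref{near}.

Suppose now that $X$ and $X'$ are separated, and define
\[
W(B')=\sum_BJ(B-B')\bigl(|\xi|_B+N|h_B-h_{B'}|\bigr).
\]
Nonzero increments of a height function are at least $2\pi$. Hence $\sup|h'|\le C\|h'\|_J^2$, so that $\sqrt N\sup|h'|\le CT(\gamma')$. Both $h'$ and $\xi'$ vanish outside the cells of $\bar X'$, in the sense that $|\xi'|_{B'}=0$ there. Lemma \ref{lem kernels}, \eqref{form} and \eqref{mean}, applied to each term of \eqref{I}, give
\[
|I(\gamma,\gamma')|\,\Omega(\gamma,\gamma')\le C_AT(\gamma')\sum_{B'\in\bar X'}W(B')\Bigl(1+\frac{\dist(B',X)}r\Bigr)^\delta.
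\]

We claim that the last sum, extended to all cells $B'$, is at most $CT(\gamma)$. For the terms with $\xi$ this follows from $\delta<\alpha'$. For the terms with $h$ and $\dist(B',X)\le10r$, it follows from $|h_B-h_{B'}|\le(h_B-h_{B'})^2$. More distant cells exist only if $X$ is small, and $h$ vanishes there. They contribute at most $CNr^{-\alpha'}\sum_B|h_B|$, which is at most $CN\|h\|_J^2$ by \eqref{Poincare}. This proves the claim.

We now integrate over the $\gamma'$ with $\bar X'\ni B'$, using \eqref{near}. Altogether the integral of the lemma is at most $C_A\eta^{-1}N^{-1/10}T(\gamma)$, which suffices for large $N$.
\end{proof}

\section{Proofs of the theorems}
\label{sec proofs}

All parameters are now fixed, and $\beta_0$ is chosen so that $N$ is large enough. By Lemmas \ref{lem activity}, \ref{lem stability} and \ref{lem KP}, Proposition \ref{prop PU} applies to the polymer gas with $a=b=\eta T$. Proposition \ref{prop rep} becomes
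\begin{equation}
\label{expansion}
Z_n(\beta(1+\tau),f)=Z_n^0(\tau)\exp\sum_{j\ge1}\int U_j(\gamma_1,\dots,\gamma_j)\,\dd\mu^j.
\end{equation}

Consider any tree on $\gamma_1,\dots,\gamma_j$. The diameter of $\bigcup X_i$ is controlled by the diameters and the distances along a path in this tree. A sum of numbers that are at least $2$ is bounded by their product. Therefore $r(\bigcup X_i)^\delta$ is at most $\prod_i(4r(X_i)^3)^\delta$ times the product of $\Omega$ over the edges of the tree. We use \eqref{tree sum} with $\kappa=|\bar I|\Omega$ and the measure $\tilde\mu$, and then \eqref{activity}. For every cell $B$ we obtain
\begin{equation}
\label{main}
\sum_{j\ge1}j\int_{X_1\ni B}|U_j|\;r\Bigl(\bigcup_iX_i\Bigr)^\delta\prod_i2^{|X_i|}\e{\eta T(\gamma_i)}\,\dd\bar\mu^j\le1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm decay}]
Take $\tau=0$. Let $f_1,\dots,f_j$ be bounded by $1$ and supported in the cells $B_1,\dots,B_j$. The joint cumulant is the mixed derivative of $\log Z_n(\beta,\sum_lt_lf_l)$ at $t=0$. In \eqref{expansion} the source enters only through the functions $F_{X,h}$. So only the terms with $\bigcup X_i\ni B_1,\dots,B_j$ contribute to this derivative.

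By Cauchy's estimate on $|t_l|\le N^{-2}/j$, each such term contributes at most $(jN^2)^j$ times its majorant. For a given term, there are at most $(\sum_i|X_i|)^{j-1}\le C_j\prod_i2^{|X_i|}$ choices of $B_2,\dots,B_j$. Their distances to $B_1$ are less than $r(\bigcup X_i)$. The weighted sum over $B_2,\dots,B_j$ is thus bounded by \eqref{main}, uniformly in $n$ and in the choice of the functions. Since $\ell$ is bounded as $n\to\infty$, this gives the theorem in the original units.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
Take $\tau=0$, and let $f$ be continuous, compactly supported and small enough for \eqref{small}. Then $\log(Z_n(\beta,f)/Z_n(\beta))$ is the difference of two series \eqref{expansion}, restricted to the terms that meet the support of $f$. By \eqref{main}, the terms with $\sum_iT(\gamma_i)+r(\bigcup X_i)>R$ contribute an amount that tends to $0$ as $R\to\infty$, uniformly in $n$. It is therefore enough to prove convergence for each fixed sequence of contours $(X_i,h_i)$.

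As $n\to\infty$, the numbers $\ell$, $A$ and $N$ converge. The Ursell functions $U^0_j$ on the torus agree with those on $\R^d$ once $L>2j$. By \eqref{Mayer}, $z$ converges, $H'$ converges in $L^1$, and the functions $V_B^0$ and $V_Y$ converge uniformly on bounded sets of fields. The kernel $D_0$ then converges locally in the norms of Lemma \ref{lem kernels}, and so do $m^0_h$ and $\cE_0(h,h')$.

The pair $(\zeta|_X,\xi)$ is a Gaussian vector in $\bigoplus_{B\in X}H^d(B)\times H^{-5d}$. Its covariance converges weakly and its trace converges, so its law converges. The integrands converge wherever $|\psi_B|\ne\pi$ for all $B$, which holds almost surely in the limit. They are uniformly integrable, because the estimates of Step 2 of Lemma \ref{lem activity} remain valid with slightly larger exponents. Hence each term converges.

The Laplace functionals of $\mathbb P_{n,\beta}$ thus converge, and are uniformly bounded, for all small complex $f$ with a given compact support. This implies convergence in distribution and convergence of moments. Translation invariance is inherited from the torus.
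\end{proof}

\begin{proof}[Proof of Theorem \ref{thm free}]
Take $f=0$. By \eqref{expansion} and \eqref{main}, $Z_n(\beta(1+\tau))$ has no zeros for $|\tau|\le N^{-2}$, and $\frac1n\log|Z_n|$ is bounded on this disc uniformly in $n$. The radius of the disc has a positive limit. The analytic functions $\frac1n\log Z_n$ are real at $\tau=0$, so they form a normal family on a fixed neighbourhood of $\beta$.

At $\tau=0$, translation invariance gives
\[
\frac1n\log Z_n(\beta)=\frac1n\log Z_n^0(0)+\frac1N\sum_{j\ge1}\int_{X_1\ni B}\frac{U_j}{|X_1|}\,\dd\mu^j.
\]
The first term converges, and the second converges by the argument of the previous proof. This holds for every $\beta\in(0,\beta_0)$. By Vitali's theorem the limit is real analytic.
\end{proof}

\end{document}
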